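# Constant-factor approximability of valued CSPs: a complete classification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which valued constraint satisfaction problems over a finite domain have a constant-factor approximation algorithm, with hard and soft constraints both allowed. The criterion is algebraic and decidable. The algorithm is deterministic and unconditional. The matching hardness assumes P ≠ NP and, in one case, the Unique Games Conjecture. Special cases classify all minimum cost CSPs and all CSPs that are robustly solvable with linear loss. We also prove that a clone on $d$ elements with symmetric operations of arities $1,\dots,d$ has symmetric operations of all arities.

## 1. Introduction

A *language* $\Gamma$ is a finite set of cost functions $\varphi:D^r\to\mathbb Q_{\ge0}\cup\{\infty\}$ on a finite set $D$. An instance of $\mathrm{VCSP}(\Gamma)$ asks to minimize $\sum_j w_j\varphi_j(\mathbf x_j)$, where the $w_j$ are positive rationals, $\varphi_j\in\Gamma$, and the $\mathbf x_j$ are tuples of variables. An assignment is *feasible* if its cost is finite. Call $\Gamma$ *approximable* if a polynomial-time algorithm finds an assignment of cost $O(\mathrm{OPT})$ in every feasible instance.

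Two special cases have received most attention. In *MinCSP* all costs are 0 or 1. In *MinCostCSP* there are hard constraints and arbitrary unary costs.

### Previous results

Khanna, Sudan, Trevisan and Williamson [15] classified the Boolean MinCSP and Min Ones problems. Exact optimization is classified on all finite domains [16, 5, 23]. For approximation on larger domains, the following was known.

* **MinCSP.** Approximability is the same as robust satisfiability with linear loss, which Dalmau and Krokhin [8] asked to characterize. For languages containing equality, Ene, Vondrák and Wu [11] showed that no algorithm beats the integrality gap of the basic LP, assuming the Unique Games Conjecture (UGC). Their matching rounding algorithm was withdrawn. For such languages, Dalmau, Krokhin and Manokaran [9] characterized finiteness of the gap by an infinite family of distributions, without a general efficient rounding. They also showed that near-unanimity is necessary, and gave algorithms for special classes.
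* **MinCostCSP.** DeHaan, Huang and Lee [10] showed that a conservative near-unanimity polymorphism is necessary and, under UGC, not sufficient. Kozik and Živný [18] proved a dichotomy for structures with a conservative majority polymorphism and left the general case open.

### New results

Put $R^0_\varphi=\{\mathbf a:\varphi(\mathbf a)=0\}$ and $R^1_\varphi=\{\mathbf a:\varphi(\mathbf a)<\infty\}$. For $n\ge1$ and $m\ge0$, let $M(n;m)$ be the set of operations $h(x_1,\dots,x_n;y_1,\dots,y_m)$ on $D$ that preserve every $R^1_\varphi$ and satisfy
$$h(R^0_\varphi,\dots,R^0_\varphi;\,R^1_\varphi,\dots,R^1_\varphi)\subseteq R^0_\varphi\qquad(\varphi\in\Gamma).$$
We call the $x_i$ *main* variables and the $y_i$ *side* variables. Write $x_\alpha=(x_{\alpha(1)},\dots,x_{\alpha(m)})$ for $\alpha:[m]\to[n]$. Consider three conditions.

* **(T)** Some $s\in M(4;0)$ satisfies $s(r,a,r,e)=s(a,r,e,a)$.
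* **(N)** For some $n\ge3$ and $f\in M(n;0)$, all $n$ operations $f(x,\dots,x,y,x,\dots,x)$ belong to $M(1;1)$, with $y$ as the side variable.
* **(S$_n$)** Some $h\in M(n;n)$ satisfies $h(x_\sigma;x)=h(x;x)$ for all $x\in D^n$ and $\sigma\in\mathrm{Sym}(n)$.

**Theorem 1.** Let $\Gamma$ be any language.

(a) If (T), (N) and (S$_n$) for all $n\le|D|$ hold, then $\Gamma$ is approximable by a deterministic algorithm.

(b) If (T) or (N) fails, then $\Gamma$ is not approximable unless P = NP.

(c) If some (S$_n$) fails and UGC holds, then $\Gamma$ is not approximable unless P = NP.

(d) It is decidable whether $\Gamma$ satisfies the conditions in (a).

A proof of UGC has been announced by OpenAI (see [18]). We keep it as an explicit hypothesis. The next two corollaries assume UGC and P ≠ NP.

**Corollary 2.** A language with finite costs is approximable if and only if the core of $(D;(R^0_\varphi)_{\varphi\in\Gamma})$ has a near-unanimity polymorphism and symmetric polymorphisms of arities $1,\dots,|D|$.

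This settles the linear-loss problem of [8]. It also shows that adding equality never changes the approximability of a MinCSP, as conjectured in [9].

**Corollary 3.** For a finite structure $\mathbf A$ on $D$, $\mathrm{MinCostCSP}(\mathbf A)$ is approximable if and only if $\mathbf A$ has a conservative near-unanimity polymorphism and, for each $n\le|D|$, a $2n$-ary polymorphism $h$ with
$$h(x;y)\in\{x_1,\dots,x_n\},\qquad h(x_\sigma;x)=h(x;x)\quad(\sigma\in\mathrm{Sym}(n)).$$

This settles the problem left open in [10, 18]. It is consistent with Brady's observation in [18] that identities alone cannot describe the boundary, since the first requirement on $h$ is not an identity.

The last result is unconditional.

**Theorem 4.** A clone on a finite set $D$ with symmetric operations of arities $1,\dots,|D|$ has symmetric operations of all arities.

Brady and Mui [4] conjectured this and proved it for $|D|\le4$. The basic LP solves a CSP exactly when there are symmetric polymorphisms of all arities [19]. So that property is decidable, which answers a question of Carvalho and Krokhin [7].

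### Method

Section 3 uses the feasible solutions of an instance as constants. This yields a retract of the instance with near-unanimity and symmetric operations. Section 4 proves hardness. Sections 5 and 6 round the LP on the retract.

Computing projections of the feasible set before solving the LP comes from [16]. Truncating marginals at many scales, and then assigning variables scale by scale, comes from [18]. The main new difficulty is that constraints of higher arity let small errors accumulate along long paths. We control this by splitting certain conflicts, in a way inspired by Zhuk's central subuniverses [23], and then shortening the paths with Simon's factorization theorem.

## 2. Tools and first reductions

An operation of arity at least 3 is *near-unanimity* (NU) if it returns $a$ whenever all but at most one of its arguments equal $a$. An operation is *symmetric* if it is invariant under all permutations of its arguments. A *polynomial* of an algebra is a term operation with some arguments fixed to constants. A relation is *subdirect* if it projects onto each factor. For a binary relation $T$, put $S+T=\{b:(a,b)\in T\text{ for some }a\in S\}$.

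We use the following published results.

**Fact A** [6, 14, 5, 23]. If a finite structure has no polymorphism satisfying the identity in (T), its CSP is NP-hard. If it has one and all its endomorphisms are permutations, its CSP is solvable in polynomial time, even with all singleton unary relations added.

**Fact B** [1]. A subuniverse of a finite product of algebras with a common $(k+1)$-ary NU term is determined by its projections onto at most $k$ coordinates.

**Fact C** [3]. Let $A$ be a finite idempotent algebra and let $R'\subseteq R$ be subuniverses of $A^n$. Suppose that $R'$ is subdirect and $R$ contains all constant tuples. Suppose also that some term takes values in $R'$ whenever its arguments lie in $R$ and at most one lies outside $R'$. Then $R'$ contains a constant tuple.

**Fact D** [17]. Consider a CSP instance whose relations are subdirect subuniverses of powers of a finite idempotent algebra in a congruence meet-semidistributive variety. (An NU term guarantees meet-semidistributivity.) A *pattern* is a walk along binary projections of constraints, and $+$ denotes concatenation. Suppose that for all closed patterns $p,q$ at the same variable and every value $a$, some pattern $j(p+q)+p$ connects $a$ to itself. Then the instance has a solution.

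**Fact E** [12, Theorems 2.8 and 8.6]. A finite algebra with at least two elements and an NU term has a unary polynomial that retracts it onto a two-element set.

**Fact F** [21]. Every nonempty word over a finite semigroup $\mathcal M$ has a factorization tree of height at most $9|\mathcal M|$ with the following property. The leaves are the letters, and at every node with more than two children, all children have the same idempotent product.

**Fact G** [11], as stated in [9, Theorem 1]. Assume UGC and P ≠ NP. A MinCSP that contains equality and has infinite basic LP integrality gap is not approximable.

### Cores

Choose $u\in M(1;0)$ with minimal range and $u\circ u=u$. Applying $u$ to an assignment preserves feasibility and every zero-cost constraint. It therefore increases the cost by at most a constant factor. So restricting $\Gamma$ to $u(D)$ does not affect approximability. Composing operations with $u$ shows that it does not affect (T), (N) or (S$_n$) either.

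**We assume from now on that every member of $M(1;0)$ is a permutation.** Any operation in $M(n;m)$ can then be made idempotent by composing it with the inverse of its diagonal. We take the witnesses of (N) and (S$_n$) to be idempotent.

### A weak form of symmetry

Call idempotent operations $f,f'\in M(n;0)$ *twins* if
$$f(x)=h(x;x_\alpha),\qquad f'(x)=h(x;x_\beta)$$
for some $h\in M(n;m)$ and $\alpha,\beta:[m]\to[n]$. We can always index the side variables by $[n]^2$ and take $\alpha,\beta$ to be the two projections. The group $\mathrm{Sym}(n)$ acts on the graph of twins by permuting variables.

* **(W$_n$)** Some connected component of this graph is invariant under $\mathrm{Sym}(n)$.

Condition (S$_n$) implies (W$_n$). Indeed, for $f(x)=h(x;x)$ we have $f(x_\sigma)=h(x_\sigma;x_\sigma)=h(x;x_\sigma)$, which is a twin of $f$.

## 3. The core of an instance

Fix an instance with a nonempty set $\Sigma$ of feasible assignments. Put $D_v=\{s(v):s\in\Sigma\}$. An *instance operation* is a family of operations on the sets $D_v$ of the form
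$$p_v(x;y)=h(x;y,s_1(v),\dots,s_l(v)),\qquad h\in M(n;m+l),\quad s_i\in\Sigma.$$
Instance operations preserve $\Sigma$. On the scope of each constraint $\varphi$, they also preserve $R^0_\varphi$ and $R^1_\varphi$.

They are closed under composition. A variable of a composite may be regarded as a side variable if each of its occurrences lies inside some side position. A side variable may also be made main, or be replaced by a member of $\Sigma$.

Choose a unary instance operation $e$ that minimizes $\sum_v|e_v(D_v)|$ and satisfies $e\circ e=e$. Put $A_v=e_v(D_v)$. By minimality, every unary instance operation with values in the sets $A_v$ permutes each $A_v$.

A *core operation* is an instance operation that takes values in the sets $A_v$ and is idempotent on them. We regard the $A_v$ as algebras whose basic operations are the core operations.

**Lemma 5.** Let $d=|D|$, and let $\kappa_1(x;y),\dots,\kappa_d(x;y)$ be binary core operations with side variable $y$. Then, for all $a,b\in A_v$,
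$$\kappa_1(a;\kappa_2(a;\dots\kappa_d(a;b)\dots))=a.$$

*Proof.* Evaluate from the inside out, starting at $b$. Two of the $d+1$ values coincide. So one of them, $b'$, satisfies $\kappa(a;b')=b'$ for a composite core operation $\kappa$.

Choose $s\in\Sigma$ with $s(v)=b'$. The unary instance operation $\kappa(\cdot\,;s)$ permutes $A_v$, and it sends both $a$ and $b'$ to $b'$. Hence $b'=a$, and all later values are $a$. ∎

**Lemma 6.** Let $(A_v)$ be any finite family of finite idempotent algebras in a congruence meet-semidistributive variety. Suppose that each simple quotient $C$ of a subalgebra of an $A_v$ either has no nontrivial automorphism or has symmetric terms of all arities up to $|C|$. Then the $A_v$ have common symmetric terms of all arities.

*Proof.* The group $G=\mathrm{Sym}(n)$ acts on the finite algebra of $n$-ary term operations of the family. Let $F$ be a minimal nonempty $G$-invariant subalgebra. We must show that $|F|=1$.

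Otherwise some evaluation map $F\to A_v$ is nonconstant. This gives a surjective homomorphism $\pi_0:F\to C$, with $C$ simple as in the statement. Put
$$\Pi=\{\pi_0\circ g:g\in G\},\qquad R=\{(\pi(t))_{\pi\in\Pi}:t\in F\}.$$
It suffices to find a constant tuple $(a,\dots,a)$ in $R$. Its preimage in $F$ would be a smaller nonempty invariant subalgebra.

Let $T$ be the projection of $R$ onto coordinates $\pi,\pi'$. The components of the bipartite graph $T$ induce congruences on both copies of $C$. So either $T$ is connected, or it is the graph of an automorphism $\phi$ with $\pi'=\phi\pi$.

All members of $\Pi$ push the uniform distribution on $F$ to the same distribution $\mu$, which has full support. Thus, in the bijective case, $T$ preserves $\mu$. In the connected case, $\mu(S+T)>\mu(S)$ for every nonempty proper subset $S$.

Let $L=\mathrm{Aut}(C)$. It acts freely on the surjections $F\to C$. So we can choose $\ell:\Pi\to L$ with $\ell(\phi\pi)=\phi\ell(\pi)$ whenever $\pi,\phi\pi\in\Pi$. Form the instance with variables $x_\psi$, $\psi\in L$, and constraints
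$$(x_{\ell(\pi)\psi})_{\pi\in\Pi}\in R\qquad(\psi\in L).$$
Repeated variables in a scope may be replaced by copies joined by equalities.

A bijective step from $x_\psi$ to $x_{\psi'}$ acts as $\psi'\psi^{-1}$. So a closed pattern of bijective steps acts as the identity. Any other closed pattern strictly increases the mass of each nonempty proper set, so its high powers connect every pair of values. Fact D therefore gives a solution.

The group $L$ acts on solutions by right translation of the indices. Fixing the points of $C$ one at a time gives a chain of subgroups from $L$ to the trivial group, with all indices at most $|C|$. Suppose a solution is fixed by one subgroup in this chain. Applying a symmetric term to its coset translates gives a solution fixed by the next larger subgroup. So some solution is fixed by $L$. That solution is constant, and gives a constant tuple in $R$. ∎

The *indicator instance* $I_n$ has variable set $D^n$. For each $\varphi$ and each matrix with $n$ columns from $R^1_\varphi$, it has the constraint $\varphi$ on the rows. Its feasible assignments are the $n$-ary operations that preserve all $R^1_\varphi$.

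**Proposition 7.** Assume (N), and (W$_n$) for all $n\le|D|$. For every feasible instance, the algebras $A_v$ have a common NU term whose arity depends only on $\Gamma$, and common symmetric terms of all arities. Moreover, (S$_n$) holds for every $n$.

*Proof.* Let $f$ witness (N). Compose $e\circ f$ with itself in a complete tree of depth $|D|$, with distinct variables at the leaves. By Lemma 5, the result $g$ is NU on every $A_v$.

We verify the hypothesis of Lemma 6. Let $C$ be a simple quotient of a subalgebra of $A_v$, with an automorphism $\phi\ne\mathrm{id}$. We claim that on $C$ every core operation $h(x;y)$ is independent of its side variables.

Place $h$ in any one position of $g$, and put
$$h'(x,z;y)=g(z_1,\dots,h(x;y),\dots,z_k).$$
Because $g$ is NU, $h'$ remains a core operation when any of its side variables are replaced by members of $\Sigma$. Every element of $A_v$ is the value at $v$ of such a member. So on $C$, the operation $h'$ commutes with $\phi$ even when some side variables are held constant. Holding first all of them constant, and then all but one, gives
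$$h'(\phi x,\phi z;a,\mathbf b)=\phi\, h'(x,z;a,\mathbf b)=h'(\phi x,\phi z;\phi a,\mathbf b).$$
Thus replacing a side argument $a$ by $\phi a$ does not change $h'$. Doing this in each position of $g(h,\dots,h)=h$ in turn shows that it does not change $h$.

Now consider the pairs of elements of $C$ that are interchangeable in every side position of every core operation. They form a congruence, because core operations can be substituted into side positions. This congruence contains all pairs $(a,\phi a)$, so it is full. This proves the claim.

Consequently, twins composed with $e$ agree on $C$. Condition (W$_n$) then gives a symmetric $n$-ary term of $C$ for each $n\le|D|$, and Lemma 6 applies.

For the last assertion, take the instance $I_n$. Precompose a symmetric $n$-ary core operation with $e$, and write the result as $h(z;s_1(x),\dots,s_l(x))$ at the variable $x\in D^n$. As a function of $(z;x)$, this belongs to $M(n;n)$. It is symmetric in $z\in D_x^n$. The projections are feasible, so $D_x$ contains $x_1,\dots,x_n$. This gives (S$_n$). ∎

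## 4. Hardness

Suppose that $\Gamma$ is approximable. A *mixed instance* has hard constraints $R^0_\varphi$ and $R^1_\varphi$, and weighted soft constraints. A soft constraint must lie in $R^1_\varphi$, and costs its weight if it lies outside $R^0_\varphi$.

Given $w>0$ and a solvable mixed instance, we can find a solution of cost $O(\mathrm{OPT}+w)$ as follows. Give the hard $R^1$ constraints total weight $w$. Give each hard $R^0$ constraint a weight equal to a large constant times the sum of $w$ and all soft weights. Then run the approximation algorithm.

With no soft constraints, this solves the CSP over all the relations $R^0_\varphi,R^1_\varphi$. By Fact A, (T) holds unless P = NP.

An $n$-ary *table* is a set of variables indexed by $D^n$, with hard constraints saying that their values form an operation in $M(n;0)$. We impose equations between entries by identifying variables.

### Failure of (N)

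For $f\in M(n;0)$, call $I\subseteq[n]$ *negligible* if putting $y$ in the positions of $I$ and $x$ elsewhere gives a member of $M(1;1)$. Let $\mathrm{Bad}(f)$ be the set of $i$ for which $\{i\}$ is not negligible.

Suppose that (N) fails. Then $[n]$ cannot be partitioned into negligible sets. Otherwise we could identify the variables within each part, add dummy variables if necessary, and obtain (N).

It follows that if $g(x)=f(x_\pi)$ for $\pi:[n]\to[m]$, then
$$\pi(\mathrm{Bad}(f))\cap\mathrm{Bad}(g)\ne\varnothing.\tag{1}$$
If not, the fibres of $\pi$ over $[m]\setminus\mathrm{Bad}(g)$ and the singletons in the other fibres would form such a partition.

We reduce from Label Cover. For every $\eta>0$ there are alphabets for which it is NP-hard to distinguish satisfiable projection games from games of value at most $\eta$ [20]. Give each vertex a table whose arity is its alphabet size. For each edge $(u,v,\pi)$, impose $f_v(x)=f_u(x_\pi)$. Also add, for that edge, unit soft constraints saying that every singleton is negligible for $f_u$ and for $f_v$.

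A satisfying labelling gives tables that are projections. Their cost per edge is bounded independently of the alphabets. So the algorithm finds a solution of average cost at most $c$ per edge, where $c$ does not depend on $\eta$.

Conversely, in any such solution, at least half the edges have both bad sets of size at most $2c$. By (1), choosing labels at random from the bad sets satisfies an expected fraction at least $1/(8c^2)$ of the edges. Taking $\eta$ smaller than this proves Theorem 1(b).

### Failure of (S$_n$)

We may assume (N). By Proposition 7, some (W$_n$) fails. So $\mathrm{Sym}(n)$ acts without a common fixed point on the set $\Omega$ of components of the twin graph.

Consider the MinCSP on $\Omega$ with constraints $v=\sigma u$, for $\sigma\in\mathrm{Sym}(n)$. It contains equality. Imposing all these constraints on two variables gives an unsatisfiable instance with LP value zero, as the uniform distributions show. By Fact G, this MinCSP is not approximable.

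We reduce it to $\Gamma$. Satisfiable instances can be solved by propagation. So assume that the optimum is positive, and let $w$ be the least weight.

Give each variable $u$ a table $f_u$. Let $l$ be the number of vertices of the twin graph. For each constraint $v=\sigma u$, introduce a chain of tables
$$\sigma f_u=f_0,\ f_1,\ \dots,\ f_l=f_v.$$
Between consecutive tables $f,f'$, introduce variables for an operation $h(x;(y_{ij})_{i,j\in[n]})$. Require $h$ to preserve all $R^1_\varphi$ and to satisfy
$$h(x;(x_i)_{ij})=f(x),\qquad h(x;(x_j)_{ij})=f'(x).$$
Express the remaining conditions for $h\in M(n;n^2)$ by soft constraints. Each gets the weight of the original constraint.

For any idempotent $f,f'\in M(n;0)$, the hard requirements can be met by
$$h(x;y)=f\bigl(f'(y_{11},\dots,y_{1n}),\dots,f'(y_{n1},\dots,y_{nn})\bigr).$$
Given an assignment in $\Omega$, choose a representative of each component. A satisfied constraint then costs nothing, by using a walk in the reflexive twin graph. A violated constraint costs at most a constant times its weight.

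Conversely, make each table idempotent and decode it to its component. All tables in a chain have the same diagonal. So a chain of zero cost decodes to a satisfied constraint. This proves Theorem 1(c). ∎

## 5. The algorithm

Fix integers $q,k\ge2$. Section 6 specifies integers $\rho,H\ge2$ that depend only on $q$ and $k$. For a shift $\theta$ and a *level* $c=0,1,2,\dots$, put
$$\tau_c=\rho^{-c},\qquad \gamma_c=\frac{\tau_c}{\rho H},\qquad G_c=\theta+\gamma_c\mathbb Z.$$
The grids are nested: $G_c\subseteq G_{c+1}$.

A *truncation* of a distribution $\lambda$ on a set $A$ is a triple $(c,K,\delta)$ such that:

1. $\lambda(a)\ge\tau_c$ for all $a\in K$;
2. $\lambda(A\setminus K)\le\delta$;
3. $\operatorname{dist}(\lambda(S),G_c)\ge(k+2)\delta$ for all $S\subseteq A$.

Condition 3 implies $\delta<\gamma_c$. For any map $e$ on $A$, the triple $(c,e(K),\delta)$ is a truncation of the image of $\lambda$ under $e$.

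**Lemma 8.** If $|A|\le q$, there is a truncation for every $\theta$ such that, for $\theta$ uniform in $[0,\gamma_0)$,
$$\Pr[a\in K]=O_{q,k}(\lambda(a))\qquad(a\in A).$$
As a function of $\theta$, the truncation is piecewise constant with $O_{q,k}(1)$ breakpoints. For rational $\lambda$, it is computable in polynomial time.

*Proof.* Put $K^c=\{a:\lambda(a)\ge\tau_c\}$ and $\delta^c=1-\lambda(K^c)$. Let $c_0=0$, and let $c_1<c_2<\cdots$ be the at most $q$ levels at which $K^c$ grows. Take the first triple $(c_i,K^{c_i},\delta^{c_i})$ that satisfies condition 3. The last one has $\delta=0$, so it always qualifies.

Before the last level, $\delta^{c_i}\le q\rho\,\tau_{c_{i+1}}=O(\gamma_{c_{i+1}})$. Consider any interval of length $\gamma_{c_i}$. The shifts in it for which $c_i$ fails are covered by $O(1)$ intervals of length $\gamma_{c_{i+1}}$. By induction, the shifts for which $c_0,\dots,c_{j-1}$ all fail are covered by $O(1)$ intervals of length $\gamma_{c_j}$.

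An element $a$ that first appears in $K^{c_j}$ is kept only for these shifts. Their probability is $O(\tau_{c_j})=O(\lambda(a))$. Elements of mass zero are never kept. The same induction lists the breakpoints. ∎

Now suppose that each variable $v$ has an algebra $A_v$ and a distribution $\lambda_v$ on it. A *constraint* on $(v_1,\dots,v_r)$ is a subuniverse of $A_{v_1}\times\dots\times A_{v_r}$. Variables may repeat. The constraint is *$\varepsilon$-feasible* if it supports a measure of total mass at least $1-\varepsilon$ whose $i$th marginal is pointwise at most $\lambda_{v_i}$, for every $i$.

**Theorem 9 (rounding).** Let $(A_v)$ be a finite family of idempotent algebras with at most $q$ elements each. Suppose they have a common $(k+1)$-ary NU term $f$ and common symmetric terms of all arities. Let $(c_v,K_v,\delta_v)$ be truncations of the $\lambda_v$ for one shift $\theta$, and let $B_v$ be the subalgebra generated by $K_v$. Then some assignment with $s(v)\in B_v$ for all $v$ satisfies every $0$-feasible constraint of arity at most $k$.

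*Proof of Theorem 1(a), given Theorem 9.* Take $k$ from Proposition 7. Take $q\ge2$ at least $|D|^r$, where $r$ is the largest arity in $\Gamma$. The algorithm has four steps.

1. Using Fact A, compute the projections $D_v$ and $D_j$ of the feasible set onto each variable $v$ and each scope $\mathbf x_j$.
2. Solve the LP over distributions $\lambda_v$ on $D_v$ and $\lambda_j$ on $D_j$, with consistent marginals, that minimizes $\sum_jw_j\lambda_j(D_j\setminus R^0_{\varphi_j})$. Its value is $O(\mathrm{OPT})$.
3. Truncate all these distributions by Lemma 8, using one shift.
4. Using Fact A, find a feasible assignment with cost zero on every constraint $j$ for which $K_j\subseteq R^0_{\varphi_j}$.

We show that the assignment in step 4 exists. Let $e$ be as in Section 3, and treat each scope as an additional variable. The algebras $A_v=e(D_v)$ and $A_j=e(D_j)$ have the terms required by Theorem 9, by Proposition 7. Push the distributions and truncations forward by $e$. The graphs of the coordinate projections $A_j\to A_v$ are then $0$-feasible.

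Theorem 9 gives consistent values, with the value of scope $j$ generated by $e(K_j)$. If $K_j\subseteq R^0_{\varphi_j}$, this value lies in $R^0_{\varphi_j}$, because instance operations preserve that relation.

By Lemma 8, the expected weight of the constraints not required to have cost zero is $O(\mathrm{OPT})$. Trying all breakpoints, and one shift in each interval between them, makes the algorithm deterministic. ∎

## 6. Proof of the rounding theorem

Each coordinate of a constraint inherits the data of its variable. For a set $W$ of coordinates, let $Z[W]$ be the constraint $Z$ restricted to $B_w$ at each $w\in W$. Put $c(W)=\min_{w\in W}c_w$.

We use three elementary facts.

* **(F1)** Projection preserves $\varepsilon$-feasibility. Restricting a coordinate $w$ adds at most $\delta_w$ to the error. Errors add when two constraints are joined along one variable. To see the last claim, reduce both shared marginals to their pointwise minimum and glue the measures.
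* **(F2)** A binary constraint $T$ on $(x,y)$ is $\varepsilon$-feasible if and only if $\lambda_y(S+T)\ge\lambda_x(S)-\varepsilon$ for all $S\subseteq A_x$. This is the max-flow min-cut theorem.
* **(F3)** If $\varepsilon<\tau_{c_x}$, then the projection of an $\varepsilon$-feasible constraint onto $x$ contains $K_x$, and hence $B_x$.

### 6.1 Monotone relations and prime conflicts

A constraint $P\subseteq B_x\times B_y$ is *$c$-monotone* if
$$\lambda_x(S)>\xi\ \Longrightarrow\ \lambda_y(S+P)>\xi\qquad(S\subseteq B_x,\ \xi\in G_c),$$
and the same holds for its converse. Such relations are closed under composition, and they are monotone for every smaller level. By (F2), they are $2\gamma_c$-feasible. So their errors do not accumulate along paths.

Let $T\subseteq B_x\times B_y$ be a constraint. A *conflict* of $T$ is a pair $X\subseteq B_x$, $Y\subseteq B_y$ with $T\cap(X\times Y)=\varnothing$. The conflict is *prime* if there are a term $t(\alpha,\beta,\beta';z_1,\dots,z_m)$ built from $f$ and pairs $(p_i,p'_i)\in T$ such that:

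* the NU identities imply $t(\alpha,\beta,\beta;\mathbf z)=t(\beta,\beta,\beta;\mathbf z)$;
* $t(X,X,B_x;\mathbf p)\subseteq X$ and $t(Y,B_y,Y;\mathbf p')\subseteq Y$.

A constraint $P$ *certifies* the conflict if $T\subseteq P\subseteq B_x\times B_y$ and $P\cap(X\times Y)=\varnothing$.

Call $T$ *$c$-good* if each of its prime conflicts is certified by a $c$-monotone constraint. Call a constraint $Z$ *tame* if $\operatorname{pr}_{xy}Z[W]$ is $c(W)$-good for every $W$ and all distinct $x,y\in W$. Projection preserves tameness. So does restricting a coordinate of maximal level.

**Lemma 10.** A composition of subdirect $c$-good relations is $c$-good.

*Proof.* Let $(X,Y)$ be a prime conflict of $T_1\circ T_2$. Lift its parameter pairs to the middle variable. Since $T_2$ is a subdirect subuniverse, the same term shows that $(X,\,Y+T_2^{-1})$ is a prime conflict of $T_1$. Let the monotone constraint $P_1$ certify it.

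Since $P_1$ is also a subdirect subuniverse, $(X+P_1,\,Y)$ is a prime conflict of $T_2$. Let the monotone constraint $P_2$ certify it. Then $P_1\circ P_2$ is monotone and certifies $(X,Y)$. ∎

To check tameness for a given conflict, we may shrink $W\supseteq\{x,y\}$ for as long as the conflict persists. The conflict stays prime, and $c(W)$ does not decrease. Call the resulting set *minimal for the conflict*.

**Lemma 11.** Let $Z$ be $\eta$-feasible of arity at most $k$. Let $W$ be minimal for a prime conflict $(X,Y)$ of $\operatorname{pr}_{xy}Z[W]$. If $\max_{w\in W}\delta_w\ge\eta$, then a $c(W)$-monotone constraint certifies the conflict. In particular, every $0$-feasible constraint of arity at most $k$ is tame.

*Proof.* Let $w\in W$ maximize $\delta_w$. Then $Z[W]$ is $(k+1)\delta_w$-feasible. Every subset mass at $w$ has distance at least $(k+2)\delta_w$ from $G_{c(W)}$. So, by (F2), passing to or from $w$ cannot take a mass down across a grid point. Thus $\operatorname{pr}_{uw}Z[W]$ is $c(W)$-monotone for each $u\in W\setminus\{w\}$.

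If $w\in\{x,y\}$, we are done. Otherwise put
$$P=\operatorname{pr}_{xw}Z[W]\circ\operatorname{pr}_{wy}Z[W].$$
This is monotone and contains $\operatorname{pr}_{xy}Z[W]$.

Suppose that $P$ meets $X\times Y$. Then there are $\beta,\beta'\in Z[W]$ with $\beta_x\in X$, $\beta'_y\in Y$ and $\beta_w=\beta'_w$. By minimality, there is $\alpha\in Z[W\setminus\{w\}]$ with $\alpha_x\in X$ and $\alpha_y\in Y$.

Lift the parameter pairs to tuples $\mathbf z$ of $Z[W]$. The tuple $t(\alpha,\beta,\beta';\mathbf z)$ lies in $Z[W\setminus\{w\}]$. Its value at $w$ does not depend on $\alpha_w$, so it lies in $B_w$. Its values at $x$ and $y$ lie in $X$ and $Y$. This contradicts the conflict. ∎

The next lemma supplies prime conflicts. A *loop* of $T$ is an element $a$ with $(a,a)\in T$.

**Lemma 12.** Suppose that $(B_x,f)$ and $(B_y,f)$ are identified by an isomorphism. Let $T\subseteq B_x\times B_y$ be a subdirect constraint with $T\circ T=T$. Let $a_0,b_0$ be loops with $(a_0,b_0)\notin T$. Then $T$ has a prime conflict such that every constraint certifying it omits $(a_0,b_0)$.

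*Proof.* Take the algebra of loops, with operation $f$, and identify loops that are $T$-related in both directions. Call the quotient $O$. On $O$, the relation $T$ induces a partial order $\le$ that is preserved by polynomials.

Call $(a,b)$ *bad* if it is the image of $(a_0,b_0)$ under a unary polynomial of $O$ and $a\not\le b$. By finiteness, we can choose a bad pair $(a,b)$ such that each of its bad polynomial images can be mapped back to it by a polynomial.

Choose a unary polynomial $e$ that fixes $a$ and $b$ and has a range $U$ of least size. Passing to a power, assume that $e\circ e=e$. Then:

$(*)$ Every polynomial $p$ with $p(U)\subseteq U$ and $p(a)\not\le p(b)$ permutes $U$.

Indeed, some polynomial $p'pe$ fixes $a$ and $b$, and its range has at most $|p(U)|$ elements.

*We claim that $U=\{a,b\}$.* Use exponents for repeated arguments. The values $ef(a^i,b^{k+1-i})$ run from $a$ to $b$ as $i$ decreases. So for some $i$, the polynomial
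$$j(x,z,y)=ef(x^i,z,y^{k-i})$$
satisfies $j(a,a,b)\not\le j(a,b,b)$. By $(*)$, each $u\in U$ equals $j(a,z,b)$ for some $z\in U$. The polynomials $j(a,z,\cdot)$ and $j(\cdot,z,b)$ now show that
$$(a,u)\text{ and }(u,b)\text{ are images of }(a,b)\text{ under polynomials }U\to U.\tag{2}$$
At least one of these two pairs is bad.

Form a graph on $U$ whose edges are the sets $\{\sigma a,\sigma b\}$, where $\sigma$ is a polynomial permutation of $U$. By (2) and $(*)$, every vertex is adjacent to $a$ or $b$. By symmetry, every vertex is adjacent to an end of every edge.

Suppose that $|U|>2$. Fact E, applied to $(U,ef)$, gives a polynomial retraction $e'$ of $U$ onto a set $\{0,1\}$. Suppose that $e'\sigma a=e'\sigma b$ for some $\sigma$. Choose $u$ on which $e'\sigma$ takes the other value. By (2), polynomials $U\to\{0,1\}$ then map $(a,b)$ to both $(0,1)$ and $(1,0)$. By $(*)$, this gives $0\le1\le0$, which is impossible.

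So $e'$ is a proper two-colouring of the graph. Take an edge containing $1$. The vertex $0$ is adjacent to one of its ends, and the colouring forces that end to be $1$. Hence $\{0,1\}=\sigma\{a,b\}$ for some $\sigma$. But then $\sigma^{-1}e'\sigma e$ fixes $a,b$ and has a two-element range. This contradiction proves the claim.

Now choose $i$ with $ef(a^{i+1},b^{k-i})=a$ and $ef(a^i,b^{k+1-i})=b$. Put
$$t(\alpha,\beta,\beta')=ef\bigl(e(\beta)^i,\,e(\alpha),\,e(\beta')^{k-i}\bigr).$$
By the NU identities, $t(\alpha,\beta,\beta)$ is independent of $\alpha$. On $O$, we have $t(a,a,z)=a$ and $t(b,z,b)=b$ for all $z$.

Lift $a$, $b$ and the parameters of $t$ to loops. Put $X=\{a\}+T$ and $Y=\{b\}+T^{-1}$. By transitivity, this is a conflict.

By finiteness and subdirectness, every $z\in B_x$ has a loop $z_0$ with $(z_0,z)\in T$. For $u,u'\in X$, the element $t(u,u',z)$ is a $T$-successor of $t(a,a,z_0)$, which is equivalent to $a$. Hence $t(X,X,B_x)\subseteq X$. Dually, $t(Y,B_y,Y)\subseteq Y$. So the conflict is prime.

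Finally, a constraint containing $T$ is preserved by polynomials with loop parameters. If it contains $(a_0,b_0)$, it contains a pair equivalent to $(a,b)$, and so it meets $X\times Y$. ∎

### 6.2 Constants and the order of assignment

For a relation of arity at most $k$ on sets of size at most $q$, consider the marginal vectors of the nonnegative measures it supports. They form a rational polyhedral cone. There are finitely many such cones. Choose a positive integer $\Lambda$ such that each is defined by homogeneous integer inequalities whose coefficient vectors have $\ell_1$-norm at most $\Lambda$.

Let $\mathcal M$ be the following finite semigroup. Its elements are a zero and all triples $(B,T,B')$, where $B,B'$ are algebras on subsets of $[q]$ with one $(k+1)$-ary operation, and $T\subseteq B\times B'$. A product composes the relations if the middle algebras agree, and is zero otherwise.

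Put
$$Q=2\Lambda+q,\qquad J=Q^q,\qquad \nu=2k^2+4k(2q)^{9|\mathcal M|},$$
$$E=2k(k+1)(1+2^q\nu),\qquad \rho=E^J,\qquad H=2\Lambda J+k+2.$$

By Dirichlet's simultaneous approximation theorem, each variable $v$ has a number $N_v\in[J]$ such that
$$\operatorname{dist}\bigl(N_v\lambda_v(a)/\tau_{c_v},\,\mathbb Z\bigr)\le1/Q\qquad(a\in A_v).\tag{3}$$
Group the variables into *classes* by the pair $(c_v,N_v)$. We process the classes in lexicographic order, including empty ones.

Give the class $(c,N)$ the error parameter $\varepsilon=E^{J-N}\gamma_c$. This parameter falls by a factor $E$ from each class to the next, and
$$\gamma_c\le\varepsilon,\qquad (k+1)\varepsilon\le E\varepsilon\le\tau_c/H.\tag{4}$$

We maintain the following invariant.

> After the class with parameter $\varepsilon$ is processed, all assigned values $s(v)$ lie in $B_v$. They satisfy every tame $\varepsilon$-feasible constraint of arity at most $k$ on the assigned variables.

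At the end, this proves Theorem 9, because $0$-feasible constraints are tame.

So fix a class $(c,N)$ with parameter $\varepsilon$. Assume that the earlier variables satisfy all tame $E\varepsilon$-feasible constraints of arity at most $k$.

### 6.3 Obstructions are trees

A *system* consists of finitely many *inner* variables and finitely many constraints, with these properties.

* Each inner variable is a copy of a variable of the current class, with the same data.
* Each constraint is tame, is $(k+1)\varepsilon$-feasible, and has arity at most $k$.
* Each constraint has at least one inner coordinate and is restricted to $B_v$ at every inner coordinate $v$. Its other coordinates, called *outer*, carry earlier variables.

A *solution* must use the values of $s$ at the outer coordinates.

A *tree over a system* is built from copies of its inner variables and constraints, respecting incidences, so that the incidence graph is a tree. Each outer coordinate is a separate leaf. By (F3) and (4), if the outer values are left free, then any value in $B_v$ at any one inner variable $v$ extends over the whole tree.

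A *path* is a chain of binary projections of constraints onto inner coordinates. A *skeleton* is a tree-shaped join of at most $2k$ projections of constraints and at most $2k$ paths, with at most $k$ outer coordinates. It defines a constraint on those outer coordinates.

**Lemma 13.** If a system has no solution, then $s$ violates the constraint defined by some skeleton over it.

*Proof.* We first show that the system is solvable if every tree over it is solvable. Inner variables that occur in no constraint can be ignored.

*Step 1: a finite cover.* Round each number $N\lambda_v(a)/\tau_c$ to the nearest integer $n_v(a)$. By (3), we have $\sum_an_v(a)=N/\tau_c$. Also $n_v(a)>0$ for $a\in K_v$.

Project a constraint onto its inner coordinates. The corresponding integer vector $(n_v(a))$ has sup-norm distance at most
$$\frac{N(k+1)\varepsilon}{\tau_c}+\frac1Q\le\frac JH+\frac1Q<\frac1\Lambda$$
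from the marginal cone of this projection. So it violates no defining integer inequality by as much as 1. It therefore lies in the cone.

Clearing denominators gives a number $n$ and lists $u_v\in B_v^n$, where $u_v$ contains every element of $K_v$. For each constraint with inner scope $(v_1,\dots,v_r)$, there are permutations $\pi_i$ of $[n]$ such that its inner projection contains
$$(u_{v_1}(\pi_1j),\dots,u_{v_r}(\pi_rj))\qquad\text{for all }j\in[n].$$

Form a cover with variables $(v,\sigma)$, for $\sigma\in\mathrm{Sym}(n)$. For each $\sigma$, place a copy of this constraint on $((v_i,\pi_i\sigma))_i$. If outer values are left free, each assignment $(v,\sigma)\mapsto u_v(\sigma j)$ satisfies the cover. Applying term operations gives:

$(**)$ With outer values free, every value in $B_v$ at any variable $(v,\sigma)$ extends over the whole cover.

*Step 2: solving the cover.* Now fix the outer values to $s$. We pin the variables of the cover one at a time, keeping all trees solvable. Pins count as unary constraints. Initially all trees are solvable, because trees over the cover are trees over the system.

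By the standard equivalence between solvability of trees and arc consistency, there are nonempty subuniverses $U_x$ such that each constraint, restricted to them, is subdirect. Suppose that no $a\in U_x$ can be used to pin $x$. For each such $a$, choose a tree that becomes unsolvable when all copies of $x$ get the value $a$. Take the disjoint union of these trees.

Let $R'$ be the set of tuples over $U_x$ that the copies of $x$ take in solutions of this forest. Define $R$ in the same way, but ignore $s$ and the existing pins. Then $R'$ is subdirect, and $R$ contains all constant tuples by $(**)$.

Apply $f$ to members of $R$, of which at most one lies outside $R'$. The result lies in $R'$, because near-unanimity restores all outer values and pins. By Fact C, $R'$ contains a constant tuple. This contradicts the choice of the trees.

So the cover has a solution. For each $v$, apply one common symmetric term of arity $n!$ to the values at the variables $(v,\sigma)$. This solves the system.

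*Step 3: pruning a tree.* We now know that an unsolvable system has an unsolvable tree. By Fact B, this tree stays unsolvable when only some nonempty set of at most $k$ outer leaves is fixed to $s$.

Keep the smallest subtree containing those leaves and their adjacent constraints. Project each remaining constraint onto its remaining coordinates. The discarded parts impose no restriction, because their outer values are free.

At most $2k$ remaining constraints have degree at least three or touch a leaf. The other constraints form at most $2k$ paths. This is the required skeleton. ∎

### 6.4 Extending the assignment

Take all tame $\varepsilon$-feasible constraints of arity at most $k$ on the earlier variables and the current class. Those involving only earlier variables are already satisfied. Restrict the others at their inner coordinates. By (F1) and (4), they form a system $\mathcal S$. A solution of $\mathcal S$ establishes the invariant.

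Suppose that $\mathcal S$ has no solution, and take a violated skeleton from Lemma 13. Its paths may be very long, so the constraint it defines need not have small error. We replace it by a violated skeleton that does have small error.

**Step 1: an unsolvable system of bounded size.** Consider one path of the skeleton. Its steps are subdirect and $c$-good. By Lemma 10, so is the composite relation of each subpath.

Identify each $B_v$ with a subset of $[q]$. The path becomes a word over $\mathcal M$. Take a factorization tree from Fact F, and retain some of its nodes as follows.

* Retain the root.
* If a retained node has at most $2q$ children, retain all of them.
* Otherwise, retain its first $q$ and its last $q$ children.

Keep the steps at the retained leaves, together with their endpoints.

Consider a retained node with $r>2q$ children. Let $x_0,\dots,x_r$ be the variables at the boundaries of its children. These variables carry the same $f$-algebra, and every child defines the same idempotent relation $T$.

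For every $i\le q$ and $j\ge r-q$, the subpath from $x_i$ to $x_j$ also defines $T$. For each pair of loops $(a,b)\notin T$, Lemma 12 and goodness give a $c$-monotone constraint on $(x_i,x_j)$ that omits $(a,b)$. Add all these constraints.

We claim that in any solution of the kept and added constraints, the endpoint values of each retained node lie in the composite relation of that node. We use induction on the height. Only nodes with more than $2q$ children need an argument.

At such a node, consecutive values among $x_0,\dots,x_q$ are $T$-related. Two of these $q+1$ values coincide, so one of them is a loop $a$. Likewise, one of the values at $x_{r-q},\dots,x_r$ is a loop $b$. The added constraints force $(a,b)\in T$. Transitivity now relates the values at $x_0$ and $x_r$, which proves the claim.

Make this replacement on every path of the skeleton. The added constraints are tame and $2\gamma_c$-feasible. So the result is a system $\mathcal S'$. It has at most $\nu$ inner variables, and by the claim it has no solution.

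Apply Lemma 13 again, now to $\mathcal S'$. We obtain a skeleton that defines a constraint $R$ of arity at most $k$ on earlier variables, and $s$ violates $R$.

**Step 2: $R$ is $E\varepsilon$-feasible.** Push a set along a path of this skeleton. Its mass falls by at most $(k+1)\varepsilon$ at each step.

The mass takes at most $2^q\nu$ different values, because $\mathcal S'$ has at most $\nu$ inner variables. So its running minimum falls fewer than $2^q\nu$ times. By (F2), the composite relation of the path is $2^q\nu(k+1)\varepsilon$-feasible.

By (F1), the error of $R$ is at most
$$2k(k+1)\varepsilon+2k\cdot2^q\nu(k+1)\varepsilon=E\varepsilon.$$

**Step 3: $R$ is tame.** Let $W$ be minimal for a prime conflict of $\operatorname{pr}_{xy}R[W]$. If some $w\in W$ has $\delta_w\ge E\varepsilon$, then Lemma 11 applies.

Otherwise, restrict each constraint of the skeleton at its coordinates in $W$. By (4), its error becomes at most
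$$(k+1)\varepsilon+kE\varepsilon\le(k+1)\tau_c/H<\tau_c.$$
All variables involved have level at most $c$. So, by (F3), the constraint projects onto $B_v$ at every coordinate $v$ that is inner or belongs to $W$.

The branches off the route from $x$ to $y$ therefore impose no restriction. Hence $\operatorname{pr}_{xy}R[W]$ is the composition of the binary projections of the restricted constraints along that route. Each of these projections is subdirect, and each is $c(W)$-good by tameness. Lemma 10 now certifies the conflict.

Thus $s$ violates a tame $E\varepsilon$-feasible constraint on earlier variables. This contradicts the invariant. So $\mathcal S$ has a solution, and Theorem 9 follows. ∎

## 7. Decidability and consequences

*Proof of Theorem 1(d).* Conditions (T) and (S$_n$), for $n\le|D|$, are finite checks. We show that (N) is equivalent to the existence of $d_1,\dots,d_l\in M(3;0)$ with $d_i(x,y,x)\in M(1;1)$ and
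$$d_1(x,x,z)=x,\qquad d_i(x,z,z)=d_{i+1}(x,x,z),\qquad d_l(x,z,z)=z.\tag{5}$$
This is a reachability problem in a finite graph.

If an $n$-ary $f$ witnesses (N), take $d_i(x,y,z)=f(x^{n-i},y,z^{i-1})$.

Conversely, suppose that the chain exists. On the core of any instance, the operations $e\circ d_i$ satisfy (5). Nesting two such chains as $d_i(x,d_j(x,y,z),z)$, in lexicographic order, gives another chain satisfying (5). By Lemma 5, nesting to depth $|D|$ also gives $d(x,y,x)=x$ for every member $d$ of the chain. These are directed Jónsson terms, which imply congruence distributivity [13]. Their number, $l^{|D|}$, does not depend on the instance.

Let $P$ be the product of the finitely many algebras on nonempty subsets of $D$ whose basic operations form such a chain. Let $r\ge2$ bound the arities in $\Gamma$. Barto's theorem [2] says that a finite relational structure whose polymorphisms generate a congruence distributive variety has an NU polymorphism. Apply it to $P$ with all subuniverses of $P^r$ as relations. This gives an NU operation $g$ of some arity $n$.

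The operation $g$ preserves the kernels of the projections, so it induces an NU operation on each factor. These induced operations jointly preserve every subuniverse of a product of at most $r$ factors.

Now take the indicator instance $I_n$. Each core algebra $A_x$, equipped with the nested chain, is a factor of $P$. Let $g_x$ be the induced operation on it, and define
$$f(x)=g_x(e_x(x_1),\dots,e_x(x_n)).$$
Then $f$ preserves every $R^0_\varphi$ and $R^1_\varphi$. Suppose that all but one of its argument tuples equal $\mathbf a\in R^0_\varphi$, and the remaining one lies in $R^1_\varphi$. The result is the image of $\mathbf a$ under $e$ on that scope, which lies in $R^0_\varphi$. So $f$ witnesses (N). ∎

*Proof of Corollary 2.* Here every $R^1_\varphi$ is full, and we have passed to the core.

Let $\kappa\in M(1;1)$. For every map $u:D\to D$, the map $x\mapsto\kappa(x;u(x))$ belongs to $M(1;0)$, so it is a permutation. Two permutations cannot differ at exactly one point. Changing $u$ at one point therefore shows that $\kappa$ ignores its side variable. So (N) says exactly that there is an NU polymorphism, and this implies (T).

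A symmetric $n$-ary polymorphism gives (S$_n$) by ignoring the side variables. Conversely, assume the conditions of Theorem 1(a). Apply Proposition 7 to the instance with one variable and no constraints. Its instance operations are polymorphisms of the relations $R^0_\varphi$, because all constant tuples are feasible. This gives symmetric polymorphisms of all arities. ∎

*Proof of Corollary 3.* Take the relations of $\mathbf A$ as hard constraints, together with all unary cost functions with values in $\{0,1,\infty\}$. Weighted sums of these express all unary costs.

For this language, $M(n;m)$ consists exactly of the polymorphisms $h$ of $\mathbf A$ with $h(x;y)\in\{x_1,\dots,x_n\}$. So (N) says that there is a conservative NU polymorphism, which implies (T). Condition (S$_n$) is the stated condition on $h$. ∎

*Proof of Theorem 4.* Restrict the clone to the range of a unary retraction with minimal range. On this set, make the given symmetric operations idempotent, as in Section 2. It suffices to find symmetric terms of all arities in the algebra $A$ with these basic operations, since we can then precompose them with the retraction.

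Suppose that $A$ does not generate a congruence meet-semidistributive variety. Then some nontrivial quotient of a subalgebra of $A$ is a reduct of a module [22]. Let $p\le|D|$ be a prime dividing the size of that module. An idempotent symmetric $p$-ary term would have the form $\sum_i\alpha x_i$ with $p\alpha=1$. This is impossible, because multiplication by $p$ is not injective.

So the variety is congruence meet-semidistributive. Every quotient of a subalgebra of $A$ has symmetric terms of arities up to $|D|$. Lemma 6 now gives symmetric terms of all arities. ∎

## References

1. K. Baker, A. Pixley. Polynomial interpolation and the Chinese remainder theorem for algebraic systems. *Math. Z.* 143, 1975.
2. L. Barto. Finitely related algebras in congruence distributive varieties have near unanimity terms. *Canad. J. Math.* 65, 2013.
3. L. Barto, M. Kozik, R. Willard. Near unanimity constraints have bounded pathwidth duality. *LICS*, 2012.
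4. Z. Brady, H. Mui. Symmetric operations on domains of size at most 4. arXiv:2102.07329.
5. A. Bulatov. A dichotomy theorem for nonuniform CSPs. *FOCS*, 2017.
6. A. Bulatov, P. Jeavons, A. Krokhin. Classifying the complexity of constraints using finite algebras. *SIAM J. Comput.* 34, 2005.
7. C. Carvalho, A. Krokhin. On algebras with many symmetric operations. arXiv:1406.5061.
8. V. Dalmau, A. Krokhin. Robust satisfiability for CSPs: hardness and algorithmic results. *ACM Trans. Comput. Theory* 5, 2013.
9. V. Dalmau, A. Krokhin, R. Manokaran. Towards a characterization of constant-factor approximable finite-valued CSPs. *J. Comput. Syst. Sci.* 97, 2018.
10. I. DeHaan, N. Huang, E. Lee. On the constant-factor approximability of minimum cost constraint satisfaction problems. *APPROX*, 2025.
11. A. Ene, J. Vondrák, Y. Wu. Local distribution and the symmetry gap: approximability of multiway partitioning problems. *SODA*, 2013; corrected version arXiv:1503.03905.
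12. D. Hobby, R. McKenzie. *The Structure of Finite Algebras*. AMS, 1988.
13. A. Kazda, M. Kozik, R. McKenzie, M. Moore. Absorption and directed Jónsson terms. In *Don Pigozzi on Abstract Algebraic Logic, Universal Algebra, and Computer Science*, Springer, 2018.
14. K. Kearnes, P. Marković, R. McKenzie. Optimal strong Mal'cev conditions for omitting type 1 in locally finite varieties. *Algebra Universalis* 72, 2014.
15. S. Khanna, M. Sudan, L. Trevisan, D. Williamson. The approximability of constraint satisfaction problems. *SIAM J. Comput.* 30, 2001.
16. V. Kolmogorov, A. Krokhin, M. Rolínek. The complexity of general-valued CSPs. *SIAM J. Comput.* 46, 2017.
17. M. Kozik. Solving CSPs using weak local consistency. *SIAM J. Comput.* 50, 2021.
18. M. Kozik, S. Živný. Constant-factor approximation of MinCostCSP with a conservative majority polymorphism. arXiv:2607.10667.
19. G. Kun, R. O'Donnell, S. Tamaki, Y. Yoshida, Y. Zhou. Linear programming, width-1 CSPs, and robust satisfaction. *ITCS*, 2012.
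20. R. Raz. A parallel repetition theorem. *SIAM J. Comput.* 27, 1998.
21. I. Simon. Factorization forests of finite height. *Theoret. Comput. Sci.* 72, 1990.
22. M. Valeriote. A subalgebra intersection property for congruence distributive varieties. *Canad. J. Math.* 61, 2009.
23. D. Zhuk. A proof of the CSP dichotomy conjecture. *J. ACM* 67, 2020.
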